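# Rigidity and generic global uniqueness in inverse backscattering for large time-dependent potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inverse backscattering for $\partial_t^2-\Delta+q(t,x)$ in every dimension $n\ge2$, with $q$ supported in a cylinder. Nursultanov, Oksanen and Stefanov proved uniqueness and Lipschitz stability for pairs of small potentials. We prove, with no smallness assumption, that a potential with zero backscattering data is zero, and that a generic smooth potential is determined by its data among all sufficiently regular potentials. Both results come with Lipschitz stability and appear to be new also for time-independent potentials. The first answers a question of Rakesh and Uhlmann.

## 1. Introduction

### 1.1. Setting

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a nonempty bounded open set. Fix $\rho_0<\rho$ with $\overline\Omega\subset B_{\rho_0}=\{|x|<\rho_0\}$. Let $X^j$ be the space of complex functions supported in $\mathbb R\times\overline B_{\rho_0}$ with
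$$\|f\|_j=\sum_{|\gamma|\le j}\|\partial_{t,x}^\gamma f\|_{L^\infty(\mathbb R;L^2(\mathbb R^n))}<\infty .$$
Let $X^j_\Omega$ be the subspace of functions supported in $\mathbb R\times\overline\Omega$. The Fréchet space $X^\infty_\Omega=\bigcap_jX^j_\Omega$ consists of the smooth functions with this support whose derivatives are all bounded. No decay in time is assumed.

Write $\Box=\partial_t^2-\Delta$. For $s\in\mathbb R$ and $\omega\in S^{n-1}$, let $u_q(t,x;s,\omega)$ solve
$$(\Box+q)u_q=0,\qquad u_q=\delta(t+s-x\cdot\omega)\quad\text{for }t<-s-\rho .$$
As in [NOS], the scattering amplitude is
$$A_q(s',\omega';s,\omega)=\int q\,u_q(t,x;s,\omega)\,\delta(t+s'-x\cdot\omega')\,dt\,dx .$$
The backscattering data are
$$\Phi(q)(\tau,\sigma,\omega)=2A_q(-\sigma-\tau,-\omega;\sigma-\tau,\omega).\tag{1.1}$$
This is $2\tilde A^\sharp(-\tau,\sigma,\omega)$ in the notation of [NOS]. We use only the delays $\sigma\in I=(-\rho,\rho)$, and measure the data in
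$$Y=L^\infty\big(\mathbb R_\tau;L^2(S^{n-1}_\omega;H^{(n-1)/2}(I_\sigma))\big).$$

### 1.2. Previous results

For time-dependent potentials, Nursultanov, Oksanen and Stefanov [NOS] proved
$$\|p-q\|_0\le C\|\Phi(p)-\Phi(q)\|_Y\tag{1.2}$$
when $n\ge3$ is odd and both $p$ and $q$ are small in a $C^k$ norm. They suggested generic local uniqueness as a next step. Stefanov [S2] proved uniqueness for ordered pairs $p\ge q$ when $n=3$. Lipschitz stability for large potentials is known for other data, which include transmitted waves [KRS, FO].

For time-independent potentials, uniqueness is known for small potentials, locally near generic potentials, and for generic pairs [ER, S3, Wa, MU]. These results do not show that any one potential is determined among all others. Rakesh and Uhlmann [RU] proved uniqueness when $p-q$ has controlled angular derivatives. Hu, Zhang, Zheng and Zou [HZZZ] recover a convex support under a sign condition near its boundary.

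Rakesh and Uhlmann [RU, §1.2] state that "even the most basic question remains open": does zero backscattering imply $q=0$ for smooth compactly supported $q$? I know of no later solution. General uniqueness was claimed in [Ra], but [RU, §1.3] identifies a gap in that proof.

### 1.3. New results

Put
$$d=n+5,\qquad k_0=6n+25,\qquad k=7n+27,\qquad K=3k .$$
These values are not optimized.

Recall that $W$ is *microlocally $H^a$* at $(x_0,\xi_0)$ if $\langle\xi\rangle^a\widehat{\chi W}$ is square integrable on an open cone containing $\xi_0$, for some $\chi\in C_c^\infty$ with $\chi(x_0)\ne0$.

**Definition.** A potential $q$ is *rough* if, for some integer $m\ge K$,
$$q(t,x)=q_0(t,x)+W(x),\qquad q_0\in X_\Omega^{m+1},\quad W\in H^m(\mathbb R^n),\quad \operatorname{supp}W\subset\overline\Omega,$$
and $W$ is not microlocally $H^{m+1}$ at any point of $\Omega\times(\mathbb R^n\setminus0)$.

Lemma 14 gives explicit examples.

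**Theorem 1 (global uniqueness).** *Let $p\in X^K_\Omega$ be arbitrary.*

*(a) If $\Phi(p)=0$, then $p=0$.*

*(b) If $q$ is rough and $\Phi(p)=\Phi(q)$, then $p=q$.*

**Theorem 2 (Lipschitz stability).** *Let $q_*$ be zero or rough, and let $M>0$. There are $\varepsilon,C>0$ such that (1.2) holds for all $p,q\in X_\Omega^K$ with*
$$\|p\|_K\le M,\qquad\|q\|_K\le M,\qquad\|q-q_*\|_0<\varepsilon .$$

The case $q_*=0$ already contains the main theorem of [NOS]. It removes the smallness of one of the two potentials, and it holds in every dimension $n\ge2$.

**Theorem 3 (generic smooth potentials).** *Let $\mathcal P$ be a closed real-linear subspace of $X^\infty_\Omega$ containing all real time-independent elements of $X^\infty_\Omega$. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal P$, containing $0$, such that the conclusion of Theorem 2 holds for every $q_*\in\mathcal G$ and every $M$. In particular,*
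$$q\in\mathcal G,\quad p\in X_\Omega^K,\quad\Phi(p)=\Phi(q)\quad\Longrightarrow\quad p=q .$$

For example, $\mathcal P$ may consist of all smooth potentials, the real ones, those with a given time period, or the real time-independent ones.

**Corollary 4 (Schrödinger operators).** *Consider $-\Delta+V$ with $V$ real, smooth and supported in $\overline\Omega$. Suppose the backscattering amplitude is given for all directions and an open interval of positive wave numbers. Then $V=0$, and every $V$ in a dense $G_\delta$ set, is determined among all such potentials.*

I do not prove that $\Phi$ is injective on all potentials. The constants in Theorem 2 come from compactness and are not explicit.

### 1.4. Method

We first prove an elliptic estimate for the linearization at any potential (Proposition 10). It replaces the Fredholm property known in the stationary case [ER, MU].

The equation $\Phi(p)=0$ is then elliptic, analytic and translation invariant. Its solutions are therefore real analytic in a spatial variable, and compact support forces $p=0$. This adapts classical proofs of analyticity for nonlinear equations, by majorants and by translation parameters [Fr, An].

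For rough potentials we use that each hyperplane is observed from both sides. The leading terms of the two observations cancel. What remains involves light ray integrals of $p-q$ multiplied by the top derivatives of $q$, and roughness forces these integrals to vanish. Isolating the top derivatives in this way is in the spirit of paralinearization [Bo].

## 2. Integral transforms

All functions $f(x)$ in this section belong to $L^2$ and are supported in $\overline B_{\rho_0}$. Let $Rf(\sigma,\omega)=\int_{x\cdot\omega=\sigma}f$ be the Radon transform. Its Fourier transform in $\sigma$ is $\hat f(\lambda\omega)$. Put
$$\mathcal H^j=L^2\big(S^{n-1};H^{j+(n-1)/2}(\mathbb R)\big),$$
and define $\mathcal H^j(I)$ in the same way. We use the standard estimate [Na, Theorem II.5.1]
$$C^{-1}\|f\|_{H^j}\le\|Rf\|_{\mathcal H^j}\le C\|f\|_{H^j},\qquad j\in\mathbb R,\tag{2.1}$$
where $C$ depends on $j$, $n$ and $\rho_0$. For a measurable weight $w(x,\omega)$, write
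$$R[wf](\sigma,\omega)=\int_{x\cdot\omega=\sigma}w(x,\omega)f(x),\qquad |w|_d=\sup_\omega\|w(\cdot,\omega)\|_{C^d(\overline B_\rho)} .$$

**Lemma 5.** *(a) For $|j|\le2$, we have $\|R[wf]\|_{\mathcal H^j}\le C|w|_d\|f\|_{H^j}$.*

*(b) Suppose $\omega\mapsto v(\cdot,\omega)\in C^d(\overline B_\rho)$ is Lipschitz. For $j=0,1$,*
$$\|R[wvf]\|_{\mathcal H^j}\le|w|_d\big(C\|R[vf]\|_{\mathcal H^j}+C_v\|f\|_{H^{j-1}}\big),$$
*where $C$ does not depend on $v$.*

*Proof.* Using a cutoff in $x$, we can write, for $|x|\le\rho_0$,
$$w(x,\omega)=\int\tilde w(\eta,\omega)e^{i\eta\cdot x}d\eta,\qquad|\tilde w(\eta,\omega)|\le C|w|_d\langle\eta\rangle^{-d}.$$
Part (a) follows from (2.1) and $\|e^{i\eta\cdot x}f\|_{H^j}\le C\langle\eta\rangle^{|j|}\|f\|_{H^j}$. For (b) it suffices to prove
$$\|R[e^{i\eta\cdot x}vf]\|_{\mathcal H^j}\le\langle\eta\rangle^2\big(C\|R[vf]\|_{\mathcal H^j}+C_v\|f\|_{H^{j-1}}\big).\tag{2.2}$$

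Set $\mathcal F_\pm f(\xi)=\int e^{-ix\cdot\xi}v(x,\pm\xi/|\xi|)f(x)\,dx$. Taking the Fourier transform in $\sigma$ and using polar coordinates gives
$$\|\langle\xi\rangle^j\mathcal F_\pm f\|_{L^2}\le C\|R[vf]\|_{\mathcal H^j}.$$
In the same way, the frequencies $|\lambda|\ge1$ contribute at most $C\sum_\pm\|\langle\xi\rangle^j\mathcal F_\pm(e^{i\eta\cdot x}f)\|_{L^2}$ to the left side of (2.2). The frequencies $|\lambda|\le1$ contribute at most $C_v\langle\eta\rangle\|f\|_{H^{-1}}$.

The unit vectors in the directions $\xi+\eta$ and $\xi$ differ by at most $C\langle\eta\rangle/\langle\xi\rangle$. Expand the corresponding difference of the weights $v$ in a Fourier integral in $x$, as above. This gives
$$|\mathcal F_\pm(e^{i\eta\cdot x}f)(\xi+\eta)-\mathcal F_\pm f(\xi)|\le C_v\langle\eta\rangle\langle\xi\rangle^{-1}\big(\langle\cdot\rangle^{-d}*|\hat f|\big)(\xi).$$
Multiply by $\langle\xi+\eta\rangle^j\le C\langle\eta\rangle\langle\xi\rangle^j$ and take $L^2$ norms. The inequalities of Peetre and Young give (2.2). ∎

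The light ray transform is $LG(t,x,\omega)=\int_{\mathbb R}G(t+r,x+r\omega)\,dr$. The next lemma is known [S1]; we include a proof.

**Lemma 6.** *If $G$ is bounded, continuous and supported in $\mathbb R\times\overline B_\rho$, and $LG=0$, then $G=0$.*

*Proof.* For $\xi\ne0$, the image of $d\omega$ under $\omega\mapsto\mu=-\omega\cdot\xi$ has a density $J(\mu,\xi)$ which is smooth and positive on $\{|\mu|<|\xi|\}$. Given $\theta\in C_c^\infty(\{|\mu|<|\xi|\})$, define the Schwartz functions
$$h_\omega(y)=\int e^{iy\cdot\xi}(\theta/J)(-\omega\cdot\xi,\xi)\,d\xi .$$
Since $LG=0$, we have $\int G(t,x)h_\omega(x-t\omega)\,dt\,dx=0$. Also
$$\int h_\omega(x-t\omega)\,d\omega=\int e^{i(t\mu+x\cdot\xi)}\theta(\mu,\xi)\,d\mu\,d\xi .$$
Hence $\hat G=0$ on $\{|\mu|<|\xi|\}$. If $\hat\varphi\in C_c^\infty(\mathbb R)$, then $\int\varphi(t)G(t,\cdot)\,dt$ and its Fourier transform both have compact support, so they vanish. Such $\varphi$ are dense in $L^1(\mathbb R)$. ∎

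## 3. The backscattering map

Let $\mathcal Q$ be the Banach space of $C^{k_0}$ functions supported in $\mathbb R\times\overline B_{\rho_0}$ with bounded derivatives up to order $k_0$. By Sobolev embedding, elements of $X^k$ have bounded continuous derivatives up to order $k_0+2$. We call a map between Banach spaces *entire* if it is holomorphic everywhere and bounded on bounded sets.

### 3.1. Plane waves

Let $\mathcal A$ be the Banach space of functions $a(t,x,\alpha,\omega)$ on $\mathbb R\times\overline B_\rho\times[0,5\rho]\times S^{n-1}$ whose $(t,x,\alpha)$-derivatives up to order $d+2$ are bounded and continuous. Let $H$ be the Heaviside function. The following is the usual progressing wave expansion [S1, NOS], with its dependence on $q$ recorded.

**Lemma 7.** *There is an entire map $\mathcal Q\ni q\mapsto a_q\in\mathcal A$ such that, with $\alpha=t+s-x\cdot\omega$,*
$$u_q=\delta(\alpha)+H(\alpha)a_q(t,x,\alpha,\omega)\qquad\text{for }|x|\le\rho,\ \alpha\le5\rho .$$
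*It commutes with translations of $(t,x)$ where both sides are defined, and $a_q(t,\cdot)$ depends only on $q$ at times in $[t-7\rho,t]$. Moreover,*
$$a_q(t,x,0,\omega)=-\frac12\int_0^\infty q(t-r,x-r\omega)\,dr.\tag{3.1}$$

*Proof.* Let $J=2n+8$, so that $k_0=3J+1$. Let $e_0(t,x,\omega)$ be the right side of (3.1), and put
$$e_j(t,x,\omega)=-\frac12\int_0^\infty\big((\Box+q)e_{j-1}\big)(t-r,x-r\omega,\omega)\,dr,\qquad1\le j\le J.$$
Each $e_j$ is a polynomial in $q$ and is of class $C^{k_0-2j}$ in $(t,x)$. It is supported where $x\cdot\omega\ge-\rho$ and $|x-(x\cdot\omega)\omega|\le\rho$. These functions solve the transport equations, so
$$u_q=\delta(\alpha)+\sum_{j=0}^Je_j\frac{\alpha_+^j}{j!}+v,\qquad(\Box+q)v=F:=-\frac{\alpha_+^J}{J!}(\Box+q)e_J,$$
with $v=0$ for $t+s<-\rho$.

Use $t'=t+s$ as the time variable; only $t'\le6\rho$ matters. There $F$ is supported in a fixed compact set of $(t',x)$. Its $(t',x,s)$-derivatives up to order $J-1$ are continuous and bounded, uniformly in $s$ and $\omega$.

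The retarded solution operator $\Box^{-1}$ commutes with these derivatives and satisfies
$$\|\Box^{-1}F(t')\|_{L^2}\le\int_{-\rho}^{t'}(t'-r)\|F(r)\|_{L^2}\,dr .$$
Consider the series $v=\sum_{l\ge0}(-\Box^{-1}q)^l\Box^{-1}F$. For $q$ in a bounded set, the derivatives of order at most $J-1$ of the $l$-th term are bounded in $L^2_x$ by $C^{l+1}/l!$. Since $J-1-(d+2)>n/2$, the series converges uniformly together with $d+2$ derivatives. Its terms are continuous polynomials in $q$, so its sum is entire.

Substituting $s=\alpha-t+x\cdot\omega$ defines $a_q$. By finite speed of propagation $v=0$ for $\alpha\le0$, which gives (3.1). The other assertions follow from uniqueness for the Cauchy problem. ∎

### 3.2. The difference of two data sets

Let $\beta=-(t+s'+x\cdot\omega)$. Let $u_q^+$ be the solution of $(\Box+q)u^+_q=0$ equal to $\delta(\beta)$ for large $t$. By time reversal,
$$u_q^+=\delta(\beta)+H(\beta)b_q(t,x,\beta,\omega),\qquad b_q(t,x,\beta,\omega)=a_{\check q}(-t,x,\beta,\omega),$$
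where $\check q(t,x)=q(-t,x)$.

Take $s=\sigma-\tau$ and $s'=-\sigma-\tau$, and define
$$\Lambda_{p,q}f(\tau,\sigma,\omega)=2\int f\,u_p\,u_q^+\,dt\,dx .$$
We have $t=\tau+\frac{\alpha-\beta}2$ and $x\cdot\omega=\sigma-\frac{\alpha+\beta}2$. Changing variables gives $\Lambda_{p,q}=R+V$, where $R$ acts at each fixed time and $V=V_1+V_2+V_3$, with
$$\begin{aligned}
V_1f&=\int_0^\infty R[a_p(\alpha)f]\big(\tau+\tfrac\alpha2,\sigma-\tfrac\alpha2,\omega\big)\,d\alpha,\\
V_2f&=\int_0^\infty R[b_q(\beta)f]\big(\tau-\tfrac\beta2,\sigma-\tfrac\beta2,\omega\big)\,d\beta,\\
V_3f&=\int_0^\infty\!\!\int_0^\infty R[a_p(\alpha)b_q(\beta)f]\big(\tau+\tfrac{\alpha-\beta}2,\sigma-\tfrac{\alpha+\beta}2,\omega\big)\,d\alpha\,d\beta .
\end{aligned}\tag{3.2}$$

For $\sigma\in I$, only $\alpha,\beta\le4\rho$ contribute. From now on we multiply $a_p$ and $b_q$ by a fixed smooth cutoff in $\alpha$ and $\beta$ respectively, equal to $1$ on $[0,4\rho]$ and supported in $[0,5\rho)$. This changes nothing for $\sigma\in I$. By Lemma 5(a), (3.2) now defines a bounded operator $V:X^0\to L^\infty(\mathbb R;\mathcal H^0)$, which is entire in $(p,q)$.

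The next identity is from [S2, NOS]. The proof below works in every dimension.

**Lemma 8.** *For $p,q\in\mathcal Q$, we have $\Phi(p)-\Phi(q)=\Lambda_{p,q}(p-q)$.*

*Proof.* Average $u_p$ and $u^+_q$ against test functions of $s$ and $s'$, so that they become classical solutions. Write $u_p=u_0+v$ and $u_q^+=u_0^+ +v^+$. Then $\Box v=-pu_p$ and $\Box v^+=-qu_q^+$.

The function $v$ is supported in a cone $|x|\le C+t$, and $v^+$ in a cone $|x|\le C-t$. These have compact intersection, so integration by parts gives $\int pu_pv^+=\int qvu_q^+$. Hence
$$\int(p-q)u_pu_q^+=\int pu_pu_0^+-\int qu_0u_q^+ .$$
The first term on the right is the averaged $A_p$. The case $p=q$ shows that the second is the averaged $A_q$. ∎

Thus $\Phi:\mathcal Q\to Y$ is entire, $D\Phi(q)=\Lambda_{q,q}$, and $D\Phi(0)=R$. We use the formula $D\Phi(q)=\Lambda_{q,q}$ and its derivatives in $q$ to define the symmetric forms $D^N\Phi(q)$ when one argument belongs only to $X^0$. Cauchy's inequalities give, for $q$ in a bounded subset of $\mathcal Q$,
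$$\|D^N\Phi(q)(f_1,\dots,f_N)\|_Y\le C^NN!\,\|f_1\|_0\prod_{i\ge2}\|f_i\|_{\mathcal Q}.\tag{3.3}$$

**Lemma 9.** *Let $f_\nu\to f$ weak-$*$ in $X^0$. Then $D^N\Phi(q)(f_\nu,f_2,\dots,f_N)\to D^N\Phi(q)(f,f_2,\dots,f_N)$ as distributions. If also $p_\nu\to p$ and $q_\nu\to q$ in $C^{k_0}_{\rm loc}$, and these sequences are bounded in $\mathcal Q$, then $\Lambda_{p_\nu,q_\nu}f_\nu\to\Lambda_{p,q}f$ as distributions.*

*Proof.* By (3.2), the transposes of these operators send a given test function to bounded functions of $(t,x)$ supported in a fixed time interval. This proves the first claim. In the second case the amplitudes converge locally uniformly, by the continuity and locality in Lemma 7. Hence the transposed test functions converge uniformly. ∎

### 3.3. Translations and derivatives

For $h=(h_0,h')\in\mathbb R^{1+n}$ put
$$T_hf(t,x)=f(t+h_0,x+h'),\qquad\tilde T_hF(\tau,\sigma,\omega)=F(\tau+h_0,\sigma+h'\cdot\omega,\omega).$$
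To $\partial=\partial_t$ associate $\tilde\partial=\partial_\tau$, and to $\partial=\partial_{x_i}$ associate $\tilde\partial=\omega_i\partial_\sigma$. Let $Y^j$ be the space with norm $\sum_{|\gamma|\le j}\|\tilde\partial^\gamma F\|_Y$.

Suppose all functions are supported in $\mathbb R\times\overline\Omega$. For $\sigma$ in a compact subset of $I$ and small $h$, Lemma 7 and (3.2) give
$$\tilde T_h\big[D^N\Phi(q)(f_1,\dots,f_N)\big]=D^N\Phi(T_hq)(T_hf_1,\dots,T_hf_N),\qquad N\ge0.\tag{3.4}$$

Call the term $D^N\Phi(q)(f_1,\dots,f_N)$ *admissible* if $q$ and all its arguments lie in $X^k_\Omega$, except possibly one argument, which lies in $X^1_\Omega$. For an admissible term we may differentiate (3.4) at $h=0$. Indeed, the difference quotients of the exceptional argument converge weak-$*$ in $X^0$, and all the others converge in $\mathcal Q$. By Lemma 9,
$$\tilde\partial\big[D^N\Phi(q)(f_1,\dots,f_N)\big]=\sum_iD^N\Phi(q)(f_1,\dots,\partial f_i,\dots,f_N)+D^{N+1}\Phi(q)(f_1,\dots,f_N,\partial q).\tag{3.5}$$
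In particular, admissible terms belong to $Y^1$.

We iterate (3.5) using the following observation.

> $(*)$ Let $j\ge2k$. If at most $j$ derivatives are distributed among factors in $X^j_\Omega$, then all but at most one of the resulting factors lie in $X_\Omega^k$.

It holds because at most one factor receives more than $j/2$ derivatives.

For $q\in X_\Omega^j$, $j\ge2k$ and $1\le|\gamma|\le j$, we obtain
$$\tilde\partial^\gamma\Phi(q)=D\Phi(q)\partial^\gamma q+\text{a sum of admissible terms with }N\ge2.\tag{3.6}$$
In particular $\Phi(q)\in Y^j$. Similarly, for $g\in X_\Omega^j$ and $|\gamma|\le j$,
$$\tilde\partial^\gamma[D\Phi(q)g]=D\Phi(q)\partial^\gamma g+\sum D^{N+1}\Phi(q)(\partial^{\gamma_0}g,\partial^{\gamma_1}q,\dots,\partial^{\gamma_N}q).\tag{3.7}$$
The sum is finite and may contain repeated terms. In each term $N\ge1$, $\gamma_0+\dots+\gamma_N=\gamma$, and $\gamma_1,\dots,\gamma_N\neq0$. Formula (3.7) holds if $q\in X_\Omega^{j+k}$. By $(*)$, it also holds if $q\in X_\Omega^j$ and $j\ge2k$.

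## 4. An elliptic estimate for large potentials

Define the weak norm
$$[f]=\sup_{0\le t_2-t_1\le1}\Big\|\int_{t_1}^{t_2}f(t)\,dt\Big\|_{H^{-1}} .$$
Directly from the definition,
$$[T_hf-f]\le C|h|\,\|f\|_0,\qquad[\partial f]\le C\|f\|_0.\tag{4.1}$$
Fix $\psi(\sigma)\in C_c^\infty(I)$ equal to $1$ near $[-\rho_0,\rho_0]$.

**Proposition 10.** *For $p,q$ in any bounded subset of $\mathcal Q$, there is a uniform constant $C$ such that*
$$\|f\|_0\le C\big(\|\psi\Lambda_{p,q}f\|_Y+[f]\big),\qquad f\in X^0 .$$

*Proof.* Since $\psi Rf=Rf$, we have
$$Rf=\psi\Lambda_{p,q}f-\psi Vf.\tag{4.2}$$

*Step 1: an exponential weight.* For $\kappa\ge1$, put $N_\kappa=\|e^{-\kappa\sigma}Rf\|_{L^\infty\mathcal H^0}$. For fixed $\kappa$ this is equivalent to $\|f\|_0$, by (2.1). Lemma 5(b), with $v=e^{-\kappa x\cdot\omega}$, gives for almost every $t$
$$\|e^{-\kappa\sigma}R[wf(t)]\|_{\mathcal H^0}\le|w|_d\big(CN_\kappa+C_\kappa\|f\|_{L^\infty H^{-1}}\big).$$
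Here $C$ is independent of $\kappa$.

Multiply (3.2) by $e^{-\kappa\sigma}$. The shifts in $\sigma$ produce the factors $e^{-\kappa\alpha/2}$, $e^{-\kappa\beta/2}$ and $e^{-\kappa(\alpha+\beta)/2}$, whose integrals are $O(1/\kappa)$. So (4.2) yields
$$N_\kappa\le C_\kappa\|\psi\Lambda_{p,q}f\|_Y+\frac C\kappa N_\kappa+C_\kappa\|f\|_{L^\infty H^{-1}} .$$
Fix $\kappa$ large and absorb the middle term. Then use $\|\cdot\|_{H^{-1}}\le\delta\|\cdot\|_{L^2}+C_\delta\|\cdot\|_{H^{-2}}$ with $\delta$ small, and absorb again. This gives
$$\|f\|_0\le C\big(\|\psi\Lambda_{p,q}f\|_Y+\|f\|_{L^\infty H^{-2}}\big).\tag{4.3}$$

*Step 2: integration by parts in time.* Fix $\tau$ and write
$$V_1f(\tau)=\int_0^{5\rho}\mathcal K(\alpha)f(\tau+\alpha/2)\,d\alpha .$$
The operator $\mathcal K(\alpha)$ is a weighted Radon transform followed by a shift in $\sigma$. Differentiating the shift costs one derivative. So, by Lemma 5(a), both $\mathcal K$ and $\partial_\alpha\mathcal K$ are uniformly bounded from $H^{-1}$ to $\mathcal H^{-2}$.

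Put $F(t)=\int_\tau^tf$. Then $\|F(t)\|_{H^{-1}}\le C[f]$ for $|t-\tau|\le3\rho$, and $f(\tau+\alpha/2)=2\partial_\alpha\big(F(\tau+\alpha/2)\big)$. Integration by parts gives $\|V_1f(\tau)\|_{\mathcal H^{-2}}\le C[f]$.

The same argument applies to $V_2$, and to $V_3$ with $\beta$ fixed. By (4.2) and (2.1),
$$\|f\|_{L^\infty H^{-2}}\le C\big(\|\psi\Lambda_{p,q}f\|_Y+[f]\big).$$
Insert this in (4.3). ∎

**Lemma 11 (regularity).** *Let $q\in X_\Omega^m$ with $m\ge K$.*

*(a) If $p\in X_\Omega^K$ and $\Phi(p)=\Phi(q)$, then $p\in X_\Omega^m$.*

*(b) If $g\in X_\Omega^0$ and $D\Phi(q)g=0$, then $g\in X_\Omega^m$.*

*Proof.* We first show that
$$p\in X^k_\Omega,\quad f\in X_\Omega^0,\quad F:=D\Phi(p)f\in Y^1\quad\Longrightarrow\quad f\in X^1_\Omega.\tag{4.4}$$
For small $h$, (3.4) gives
$$\psi D\Phi(p)(T_hf-f)=\psi(\tilde T_hF-F)-\psi\big(D\Phi(T_hp)-D\Phi(p)\big)T_hf .$$
The right side is $O(|h|)$ in $Y$. Proposition 10 and (4.1) give $\|T_hf-f\|_0=O(|h|)$, which proves (4.4).

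(a) Suppose $p\in X_\Omega^j$ with $K\le j<m$, and let $|\gamma|=j$. We have $\Phi(p)=\Phi(q)\in Y^{j+1}$, so (3.6) shows that $D\Phi(p)\partial^\gamma p\in Y^1$. By (4.4), $p\in X_\Omega^{j+1}$.

(b) Suppose $g\in X_\Omega^j$ with $0\le j<m$, and let $|\gamma|=j$. Since $m\ge3k$, either $j+k\le m$ or $j\ge2k$. So (3.7) applies, and in each term of its sum all but at most one of the arguments lie in $X^k_\Omega$. Every argument lies in $X^1_\Omega$, because $|\gamma_0|<j$ and $|\gamma_i|<m$. These terms are therefore admissible, and $D\Phi(q)\partial^\gamma g\in Y^1$. By (4.4), $g\in X_\Omega^{j+1}$. ∎

## 5. Proof of Theorem 1(a)

Let $\Phi(p)=0$. Lemma 11(a), with $q=0$, gives $p\in X_\Omega^\infty$. Fix $l=2k$. In this section constants may depend on $p$, but not on $N$ or $j$.

We need two estimates for functions in $X^\infty_\Omega$. The first is
$$\|D^N\Phi(p)(f_1,\dots,f_N)\|_{Y^l}\le C^NN!\prod_{i=1}^N\|f_i\|_l.\tag{5.1}$$
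To prove it, apply (3.5) at most $l$ times. This produces at most $(N+l)^l$ terms, each involving a derivative of $\Phi$ of order at most $N+l$. Bound each term by (3.3), putting the most differentiated $f_i$ first and using $(*)$ for the others. The factors polynomial in $N$ are absorbed into $C^N$.

The second is
$$\|f\|_l\le C\big(\|D\Phi(p)f\|_{Y^l}+\|f\|_{l-1}\big).\tag{5.2}$$
Indeed, for $|\gamma|=l$, (3.7) and (3.3) bound $\|D\Phi(p)\partial^\gamma f\|_Y$ by the right side of (5.2). Also $[\partial^\gamma f]\le C\|f\|_{l-1}$ by (4.1). Now apply Proposition 10 to $\partial^\gamma f$.

Put $p_j=\partial_{x_1}^jp/j!$ and $\mu_j=\|p_j\|_l$. Differentiate $\Phi(p)=0$ exactly $j\ge1$ times using (3.5). Faà di Bruno's formula gives
$$D\Phi(p)p_j=-\sum_{N=2}^j\frac1{N!}\sum_{\substack{j_1+\dots+j_N=j\\ j_i\ge1}}D^N\Phi(p)(p_{j_1},\dots,p_{j_N}).$$
Note that $\|p_j\|_{l-1}\le\mu_{j-1}$. By (5.1) and (5.2), there is $A\ge1$ such that
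$$\mu_j\le A\mu_{j-1}+\sum_{N=2}^jA^N\sum_{\substack{j_1+\dots+j_N=j\\ j_i\ge1}}\mu_{j_1}\cdots\mu_{j_N},\qquad j\ge1.\tag{5.3}$$

Let $\delta=1/(4A^2)$, and choose $z>0$ with $Az(\mu_0+\delta)\le\delta/2$. Put $S_J=\sum_{j=1}^J\mu_jz^j$, so that $S_0=0$. Every index $j_i$ in (5.3) is less than $j$. Hence, if $S_J\le\delta$,
$$S_{J+1}\le Az(\mu_0+S_J)+\sum_{N\ge2}(AS_J)^N\le\frac\delta2+2A^2\delta^2=\delta .$$
By induction, $\mu_j\le\delta z^{-j}$ for all $j\ge1$. Sobolev embedding gives
$$\sup|\partial_{x_1}^jp|\le Cz^{-j}j! .$$
So $p$ is real analytic on every line parallel to the $x_1$-axis. It has compact support on each such line, and therefore $p=0$. ∎

## 6. Rough potentials

For $\varphi\in C_c^\infty(\mathbb R)$, let $\langle F\rangle_\varphi=\int\varphi(t)F(t,\cdot)\,dt$ denote the time average of a potential or of data. Put $|\varphi|_*=\sum_{i\le2}\|\varphi^{(i)}\|_{L^1}$. By (3.1),
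$$c_q(t,x,\omega):=2(a_q+b_q)(t,x,0,\omega)=-\int_0^\infty\big(q(t-r,x-r\omega)+q(t+r,x-r\omega)\big)\,dr .$$
This is linear in $q$, and
$$c_q(t,x,\omega)+c_q(t,x,-\omega)=-Lq(t,x,\omega)-Lq(t,x,-\omega).\tag{6.1}$$

**Lemma 12.** *(a) For $q\in\mathcal Q$, $f\in X^0$ and $\sigma\in I$,*
$$\partial_\sigma\langle D\Phi(q)f\rangle_\varphi=\partial_\sigma R\langle f\rangle_\varphi+\langle R[c_qf]\rangle_\varphi+S_\varphi(q)f.\tag{6.2}$$
*Here $S_\varphi:\mathcal Q\to\mathcal L(X^0,\mathcal H^1)$ is entire, with norm at most $C|\varphi|_*$ on bounded sets.*

*(b) If $E$ is an admissible term with $N\ge2$, then $\|\partial_\sigma\langle E\rangle_\varphi\|_{\mathcal H^1(I)}\le C_E|\varphi|_*$.*

*Proof.* (a) We suppress $\omega$. We have $\langle V_1f\rangle_\varphi(\sigma)=\int_0^\infty G(\alpha,\sigma-\alpha/2)\,d\alpha$, where
$$G(\alpha,z)=\int\varphi(t-\alpha/2)\,R[a_q(\alpha)f](t,z)\,dt .$$
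By Lemma 5(a), $G$ and its first two $\alpha$-derivatives are bounded in $\mathcal H^0$ by $C|\varphi|_*\|f\|_0$. They vanish for $\alpha\ge5\rho$. Integration by parts gives
$$\partial_\sigma\int_0^\infty G(\alpha,\sigma-\tfrac\alpha2)\,d\alpha=2G(0,\sigma)+2\int_0^\infty(\partial_\alpha G)(\alpha,\sigma-\tfrac\alpha2)\,d\alpha.\tag{6.3}$$
Applying (6.3) to $\partial_\alpha G$ shows that the last integral lies in $\mathcal H^1$.

The term $V_2$ is treated in the same way. The two boundary terms add up to $\langle R[c_qf]\rangle_\varphi$. For $V_3$, apply (6.3) once in $\alpha$ and once in $\beta$; this gives $\langle V_3f\rangle_\varphi\in\mathcal H^2$. All the remainders are linear or bilinear in $a_q,b_q\in\mathcal A$, with bounds $C|\varphi|_*\|f\|_0$. This proves (a).

(b) Differentiating (6.2) in $q$ removes its first term. Thus, for $N\ge2$,
$$\|\partial_\sigma\langle D^N\Phi(q)(f_1,\dots,f_N)\rangle_\varphi\|_{\mathcal H^0(I)}\le C_N|\varphi|_*\|f_1\|_0\prod_{i\ge2}\|f_i\|_{\mathcal Q}.$$
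This bound applies to $E$. By (3.5), it also applies to each term of $\partial_\sigma E=\sum_i\omega_i\tilde\partial_{x_i}E$. So both $\partial_\sigma\langle E\rangle_\varphi$ and $\partial_\sigma^2\langle E\rangle_\varphi$ are $O(|\varphi|_*)$ in $\mathcal H^0(I)$. ∎

The next proposition contains Theorem 1(b).

**Proposition 13.** *Let $q$ be rough. Then $g=0$ in each of the following cases:*

1. *$g=p-q$, where $p\in X_\Omega^K$ and $\Phi(p)=\Phi(q)$;*
2. *$g\in X_\Omega^0$ and $D\Phi(q)g=0$.*

*Proof.* Write $q=q_0+W$, with $m$ as in the definition. In case 2 put $p=q$. By Lemma 11, $p,g\in X_\Omega^m$. Fix $i$, and write $\partial=\partial_{x_i}$ and $u=\partial^mg\in X^0_\Omega$.

*Step 1: the top derivatives.* Apply $\tilde\partial^m$ to the hypothesis. By (3.6) and (3.7), the two cases give, respectively,
$$D\Phi(p)u+\big(D\Phi(p)-D\Phi(q)\big)\partial^mq+E=0,$$
$$D\Phi(p)u+D^2\Phi(q)(\partial^mq,g)+E=0 .$$
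In both, $E$ is a linear combination of admissible terms with $N\ge2$.

Apply $\partial_\sigma\langle\cdot\rangle_\varphi$ and use Lemma 12. In case 2, use also the derivative of (6.2) with respect to $q$ in the direction $g$. Since $c_q$ is linear in $q$, both cases yield
$$\big\|\partial_\sigma R\langle u\rangle_\varphi+\langle R[c_pu]\rangle_\varphi+\langle R[c_g\partial^mq]\rangle_\varphi\big\|_{\mathcal H^1}\le C|\varphi|_*.\tag{6.4}$$
The constant is independent of $\varphi$. We could replace $\mathcal H^1(I)$ by $\mathcal H^1$ because all three terms are supported in $|\sigma|\le\rho_0$.

*Step 2: the second term of (6.4) lies in $\mathcal H^1$.* The last two terms in (6.4) are $O(|\varphi|_*)$ in $\mathcal H^0$, so the first is too. By (2.1),
$$\|\langle u\rangle_\varphi\|_{H^1}\le C|\varphi|_*\qquad\text{for all }\varphi.\tag{6.5}$$
Now fix $\varphi$. On $\operatorname{supp}\varphi\times\overline B_{\rho_0}$ we can write
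$$c_p=\int\tilde c(\mu,\eta,\omega)e^{i(\mu t+\eta\cdot x)}d\mu\,d\eta,\qquad|\tilde c|\le C\langle(\mu,\eta)\rangle^{-d}.$$
Therefore
$$\langle R[c_pu]\rangle_\varphi=\int\tilde c(\mu,\eta,\omega)\,R\big(e^{i\eta\cdot x}\langle u\rangle_{e^{i\mu t}\varphi}\big)\,d\mu\,d\eta .$$
By (6.5), the integrand has $\mathcal H^1$ norm at most $C\langle(\mu,\eta)\rangle^{3-d}$. This is integrable on $\mathbb R^{1+n}$, because $d=n+5$.

*Step 3: opposite directions.* We now know that
$$\partial_\sigma R\langle u\rangle_\varphi+\langle R[c_g\partial^mq]\rangle_\varphi\in\mathcal H^1 .$$
The first term is odd under $(\sigma,\omega)\mapsto(-\sigma,-\omega)$. Taking the even part and using (6.1), we get
$$\langle R[\ell\,\partial^mq]\rangle_\varphi\in\mathcal H^1,\qquad\text{where }\ \ell(t,x,\omega)=Lg(t,x,\omega)+Lg(t,x,-\omega).$$
The contribution of $q_0\in X_\Omega^{m+1}$ lies in $\mathcal H^1$ by Lemma 5(a). Hence
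$$R[v\,\partial_{x_i}^mW]\in\mathcal H^1\quad\text{for every }i,\qquad\text{where }\ v=\langle\ell\rangle_\varphi.\tag{6.6}$$

*Step 4: roughness.* The weight $v$ satisfies the hypothesis of Lemma 5(b), since $g\in\mathcal Q$. Suppose $v(x_0,\omega_0)\ne0$ for some $x_0\in\Omega$. Choose $\chi\in C_c^\infty(\Omega)$ with $\chi(x_0)\ne0$, and a neighborhood $\Theta$ of $\omega_0$, such that $|v|$ is bounded below on $\operatorname{supp}\chi\times\Theta$.

Apply Lemma 5(b) with $j=1$ and $w=\chi(x)1_\Theta(\omega)/v$. By (6.6),
$$1_\Theta\,R(\chi\,\partial_{x_i}^mW)\in\mathcal H^1 .$$
Taking the Fourier transform in $\sigma$ shows that $\partial_{x_i}^mW$ is microlocally $H^1$ at $(x_0,\omega_0)$. Choose $i$ so that the $i$-th component of $\omega_0$ is nonzero. Then $\partial_{x_i}^m$ is elliptic at $(x_0,\omega_0)$, so $W$ is microlocally $H^{m+1}$ there. This contradicts roughness.

Thus $v=0$ on $\Omega\times S^{n-1}$. Since $\varphi$ was arbitrary, $\ell=0$ on $\mathbb R\times\Omega\times S^{n-1}$.

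*Step 5: light rays.* We have $(\partial_t\pm\omega\cdot\nabla_x)Lg(t,x,\pm\omega)=0$. Hence, for $x\in\Omega$,
$$0=(\partial_t-\omega\cdot\nabla_x)\ell=2L(\partial_tg)(t,x,\omega).$$
By continuity this holds for $x\in\overline\Omega$. So $L(\partial_tg)$ vanishes on every light ray meeting $\operatorname{supp}g$, and hence everywhere. Lemma 6 gives $\partial_tg=0$.

It follows that $\ell=2Lg$. The same reasoning now gives $Lg=0$ everywhere, and so $g=0$. ∎

## 7. Stability and genericity

### Proof of Theorem 2

Suppose the theorem fails. Then there are $p_\nu\ne q_\nu$, bounded in $X^K_\Omega$, with $\|q_\nu-q_*\|_0\to0$ and
$$\delta_\nu:=\|p_\nu-q_\nu\|_0>\nu\,\|\Phi(p_\nu)-\Phi(q_\nu)\|_Y .$$
Put $g_\nu=(p_\nu-q_\nu)/\delta_\nu$. Then $\|g_\nu\|_0=1$, and $\Lambda_{p_\nu,q_\nu}g_\nu\to0$ in $Y$ by Lemma 8. By Proposition 10, there are $c>0$, $t_\nu\in\mathbb R$ and $h_\nu\in[0,1]$ such that, for large $\nu$,
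$$\Big\|\int_{t_\nu}^{t_\nu+h_\nu}g_\nu\,dt\Big\|_{H^{-1}}\ge c .$$

Translate $p_\nu,q_\nu,g_\nu$ in time by $t_\nu$, keeping the same names. After passing to a subsequence, we may assume:

- $p_\nu\to p$ and $q_\nu\to q$ in $C_{\rm loc}^{k_0}$, with $p,q\in X_\Omega^K$;
- $g_\nu\to g$ weak-$*$ in $X_\Omega^0$;
- $h_\nu\to h$ and $\delta_\nu\to\delta\ge0$.

The integrals $\int_0^{h_\nu}g_\nu\,dt$ converge to $\int_0^hg\,dt$ weakly in $L^2$. Their supports lie in $\overline\Omega$, so they converge strongly in $H^{-1}$. Hence $g\ne0$.

Lemma 9 gives $\Lambda_{p,q}g=0$. Since $p-q=\delta g$, Lemma 8 gives $\Phi(p)=\Phi(q)$.

If $q_*=0$, then $q=0$. If $q_*=q_0+W$ is rough, then $q-W$ is a weak-$*$ limit of time translates of $q_0$. It therefore belongs to $X_\Omega^{m+1}$, and $q$ is rough. In either case Theorem 1 gives $p=q$, so that
$$D\Phi(q)g=\Lambda_{q,q}g=0 .$$
This forces $g=0$, by (2.1) if $q=0$ and by Proposition 13 if $q$ is rough. We have reached a contradiction. ∎

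### Explicit rough functions

**Lemma 14.** *Let $\zeta\in C^\infty(\mathbb R^n)$ be real with $\{\zeta\ne0\}=\Omega$, and let $(\omega_j)$ be a dense sequence in $S^{n-1}$. The series*
$$W(x)=\zeta(x)\sum_{j\ge1}2^{-j(m+1/2)}\cos(2^j\omega_j\cdot x)$$
*converges in $C^m$. Its sum is not microlocally $H^{m+1}$ at any point of $\Omega\times(\mathbb R^n\setminus0)$.*

*Proof.* The $j$-th term has $C^m$ norm $O(2^{-j/2})$, which gives convergence.

Let $\chi\in C_c^\infty$ be nonzero at some point of $\Omega$. Let $D_j$ be the unit ball centered at $2^j\omega_j$. All the other frequencies $\pm2^i\omega_i$ are at distance at least $2^{j-1}$ from this center. Hence, on $D_j$ and for every $N$,
$$\widehat{\chi W}(\xi)=\tfrac12\,2^{-j(m+1/2)}\,\widehat{\chi\zeta}(\xi-2^j\omega_j)+O(2^{-jN}).$$
The function $\widehat{\chi\zeta}$ is entire and nonzero, so it does not vanish identically on the unit ball. Therefore, for some $c>0$ and all large $j$,
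$$\int_{D_j}\langle\xi\rangle^{2m+2}|\widehat{\chi W}|^2\,d\xi\ge c\,2^j .$$
Every nonempty open cone contains infinitely many of the balls $D_j$. ∎

### Proof of Theorem 3

For $M\in\mathbb N$, let $\mathcal U_M$ be the set of $q_*\in X_\Omega^0$ for which the conclusion of Theorem 2 holds with this $M$ and some $\varepsilon,C$. By the triangle inequality, $\mathcal U_M$ is open in $X_\Omega^0$. By Theorem 2, it contains $0$ and all rough potentials.

We show that the open set $\mathcal U_M\cap\mathcal P$ is dense in $\mathcal P$. Let $q_0\in\mathcal P$, $m\ge K$ and $\delta>0$. Take $W$ from Lemma 14, and let $W_J\in\mathcal P$ be its partial sums.

The potential $q_0+\delta W$ is rough, so it lies in $\mathcal U_M$. Hence $q_0+\delta W_J\in\mathcal U_M\cap\mathcal P$ for large $J$. Moreover $\|\delta W_J\|_m\le C_m\delta$, uniformly in $J$. Since $m$ and $\delta$ are arbitrary, density follows.

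By Baire's theorem, $\mathcal G=\mathcal P\cap\bigcap_M\mathcal U_M$ is a dense $G_\delta$ subset of $\mathcal P$. For the last assertion of the theorem, take $q_*=q$ and $M\ge\max(\|p\|_K,\|q\|_K)$. ∎

### Proof of Corollary 4

Up to a nonzero factor independent of $V$, the backscattering amplitude at wave number $\lambda$ is
$$\mathsf a_V(\lambda,\omega)=\int e^{i\lambda x\cdot\omega}V(x)U(x,\lambda,\omega)\,dx,\qquad U=e^{i\lambda x\cdot\omega}-(-\Delta+V-\lambda^2)^{-1}\big(Ve^{i\lambda x\cdot\omega}\big).$$
For real $\lambda$ the resolvent is the outgoing one. By the standard continuation of the cutoff resolvent, $\mathsf a_V$ is meromorphic in $\operatorname{Im}\lambda>0$ and across $(0,\infty)$. Its values on an interval therefore determine it for large $\operatorname{Im}\lambda$.

For such $\lambda$, energy estimates justify the Fourier–Laplace transform in time, and $U=\int e^{i\lambda t}u_V(t,x;0,\omega)\,dt$. Formula (1.1), now taken for all real $\sigma$, reads
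$$\Phi(V)(\tau,\sigma,\omega)=2\int V(x)\,u_V(2\sigma-x\cdot\omega,x;0,\omega)\,dx .$$
It vanishes for $\sigma<-\rho$, and
$$\mathsf a_V(\lambda,\omega)=\int e^{2i\lambda\sigma}\,\Phi(V)(\tau,\sigma,\omega)\,d\sigma .$$
So $\mathsf a_V$ determines $\Phi(V)$. Apply Theorem 3 with $\mathcal P$ the space of real time-independent potentials. ∎
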